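\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Hurwitz spaces of simple covers: monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
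The Hurwitz space of simply branched covers of the sphere, of degree $d$ and genus $g$, is a finite covering of the configuration space of the branch points. We show that its monodromy group is the full alternating or symmetric group for every $d\ge5$ and every $g\ge0$. The same holds when arbitrary ramification is allowed over one further point. The proof is an induction on the number of branch points. For polynomials, a winding number at infinity refines the answer, and we obtain the exact monodromy group of the Lyashko--Looijenga map in every degree $n\ge5$.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $d\ge3$ and $g\ge0$, and a partition $\mu$ of $d$ with $\ell$ parts. Let $\Hur(d,g,\mu)$ be the space of degree $d$ maps $f:C\to\CP^1$, with $C$ a connected curve of genus $g$, that have ramification profile $\mu$ over $\infty$ and are simply branched over
\[
b=2g-2+d+\ell
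\]
further points. Recording these points defines a finite covering $\Hur(d,g,\mu)\to\Conf_b(\C)$. The braid group $B_b$ acts on a fiber $X=X(d,g,\mu)$, and we write $G(X)\le\Sym(X)$ for its image. The choice $\mu=(1^d)$ gives the classical Hurwitz space of simple covers, and $(g,\mu)=(0,(d))$ gives polynomials.

\para{Main Question} What is the group $G(X)$? That is, which permutations of the covers with given branch points can be produced by moving the branch points?

\medskip

Clebsch and Hurwitz \cite{clebsch,hurwitz} showed that the group is transitive when $\mu=(1^d)$. The problem of identifying it was taken up by Cohen \cite{cohen}, by Kluitmann \cite{kluitmann}, and by Eisenbud--Elkies--Harris--Speiser \cite{EEHS}, whose structure theorems concern degrees three and four. We answer the question in all the remaining degrees.

\begin{maintheorem}\label{thm:A}
Let $d\ge5$, let $g\ge0$, and let $\mu$ be any partition of $d$. Then the monodromy group of $X=X(d,g,\mu)$ contains $\Alt(X)$.
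\end{maintheorem}

\begin{remark}
The bound on $d$ is sharp. For simple covers of degree three the group is symplectic \cite{cohen}, and in degree four the quotient $S_4\to S_3$ provides a system of blocks.
\end{remark}

\begin{remark}
The standard generators of $B_b$ are conjugate, so $G(X)=\Sym(X)$ exactly when $\sigma_1$ acts as an odd permutation. By Lemma \ref{lemma:orders}, this happens exactly when the number of covers whose first two monodromy transpositions are disjoint is $2$ mod $4$. We evaluate this congruence in closed form only for polynomials.
\end{remark}

For polynomials there is a finer covering to consider. The Lyashko--Looijenga map \cite{looijenga} sends $f(z)=z^n+a_2z^{n-2}+\dots+a_n$ to its set of critical values. Over $\Conf_{n-1}(\C)$ it is a covering of degree $n^{n-2}$. The substitutions $f(z)\mapsto f(\zeta z)$ with $\zeta^n=1$ act freely on a fiber, with quotient $X(n,0,(n))$.

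\begin{maintheorem}\label{thm:B}
Let $n\ge5$ and $N=n^{n-3}$. The monodromy group of the Lyashko--Looijenga map in degree $n$ is
\[
\Big\{v\in(\Z/n\Z)^N : \sum v_i=0\Big\}\rtimes G_n,
\]
where $G_n=S_N$ if $n\equiv1\pmod 4$ and $G_n=A_N$ otherwise.
\end{maintheorem}

\para{From covers to translation surfaces} Covers can be pictured in the strip model that Salter \cite{salter} introduced for strata of polynomials. He views $df/f$ as a translation surface assembled from one strip for each zero of $f$. Loops are built by sliding the cone points through the strips, and the monodromy is constrained by a crossed homomorphism that records winding numbers.

The strip model makes sense in every genus, and it displays a cover as a chain of cylinders running from the zeroes to the poles. These cylinders illustrate two operations on tuples of transpositions. Full twists, which shear them, give braids of small support, which settle the case of quintic polynomials. Deleting a transposition, which cuts along them and removes one cone point, drives an induction on $b$. A winding number in the cylinder at infinity accounts for the condition $\sum v_i=0$ in Theorem \ref{thm:B}.

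\para{Related work} The closest earlier result is the theorem of Roberts--Venkatesh \cite{RV}, which treats a large class of finite groups. Applied to transpositions in $S_d$, it gives Theorem \ref{thm:A} for $\mu=(1^d)$ once $g$ is sufficiently large in terms of $d$. Their argument is asymptotic in the number of branch points with the group fixed. It therefore does not reach any fixed genus as $d$ grows, and it does not apply to polynomials. Individual cases have been computed, among them the degree $25$ family of quintics \cite{roberts}; we prove that case by hand. We know of no earlier result that covers every genus for some $d\ge5$. The relation between logarithmic differentials and Hurwitz spaces is also studied by Chen--Mullane--Salter--Tahar \cite{CMST}.

Several of our tools are classical. The description of covers by transpositions, and the recursion that merges a branch point with $\infty$, are due to Hurwitz. Producing $3$-cycles as commutators goes back to Jordan and Bochert. Separating inequivalent simple quotients is P.~Hall's method, used for monodromy groups in \cite{DT,RV}. The classification of finite simple groups is not needed.

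\para{Outline} Section \ref{section:surfaces} sets up the strip model and proves three lemmas about it. Section \ref{section:winding} gives the upper bound in Theorem \ref{thm:B}. In Section \ref{section:construct} we treat quintics and construct monodromy elements of small support. Section \ref{section:generating} completes the proofs of both theorems.

\section{Covers as translation surfaces}\label{section:surfaces}

This section describes the points of $X$ by gluing strips, and records the effect of the two kinds of motion that we need. We then show that a cover is determined by the way half-twists act on it.

\subsection{Strips and cylinders}
Place the branch points at $\exp(x_j+iy_j)$, where $x_1<\dots<x_b$ and $0<y_1<\dots<y_b<2\pi$. The form $df/f$ makes the complement of the zeroes and poles of $f$ a translation surface, with $\log f$ as a local coordinate. The horizontal leaves issuing from a zero of $f$ fill a strip of height $2\pi$.

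Accordingly, take $d$ copies of $\C/2\pi i\Z$. The $j^{th}$ critical point lies on two of them. Slit both along the horizontal ray running to the right from $x_j+iy_j$, and glue them crosswise. The pair of strips involved is a transposition $t_j\in S_d$, and the tuple $(t_1,\dots,t_b)$ determines the surface.

We regard a tuple as a graph with vertices $1,\dots,d$ and labeled edges $t_j$. The surface is connected exactly when the graph is, or equivalently when the $t_j$ generate $S_d$. The part of the surface between $x_k$ and $x_{k+1}$ is a union of cylinders, whose circumferences are $2\pi$ times the cycle lengths of $t_1\cdots t_k$. The half-infinite cylinders to the right of $x_b$ surround the poles.

Thus $X(d,g,\mu)$ is the set of tuples of $b$ transpositions that generate $S_d$ and whose product has cycle type $\mu$, taken up to simultaneous conjugation. We call it a \emph{Hurwitz set} of degree $d$ and length $b$. Passing one cone point across the slit of its neighbor gives the Hurwitz move
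\[
\sigma_i:(\dots,t_i,t_{i+1},\dots)\mapsto(\dots,t_it_{i+1}t_i,\ t_i,\dots),
\]
and these moves define the action of $B_b$. We use the following theorem throughout.

\begin{theorem}[Kluitmann \cite{kluitmann}]\label{theorem:transitive}
Two tuples of transpositions of the same length, each generating $S_d$ and having the same product, lie in the same orbit of the braid group. In particular, $B_b$ is transitive on $X(d,g,\mu)$.
\end{theorem}

\begin{definition}[Shear]
The \emph{$k^{th}$ shear} is the full twist $\Delta_k=(\sigma_1\cdots\sigma_{k-1})^k$. It conjugates each of $t_1,\dots,t_k$ by the product $t_1\cdots t_k$, and leaves the other entries alone.
\end{definition}

Geometrically, $\Delta_k^{\pm1}$ slides the first $k$ cone points vertically by $2\pi$, shearing the cylinders between $x_k$ and $x_{k+1}$.

\subsection{Trees and half-twists}
The product of the edges of a spanning tree, in any order, is a $d$-cycle. By Cayley's formula, $X(d,0,(d))$ therefore consists of the $d^{d-3}$ trees on $d$ unlabeled vertices with labeled edges.

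\begin{lemma}\label{lemma:trees}
Every edge-labeled tree on $d$ vertices occurs as the first $d-1$ entries of a point of $X=X(d,g,\mu)$. Hence $|X|\ge d^{d-3}$. If $d=5$ and $b\ge5$, then $|X|\ge125$.
\end{lemma}

\begin{proof}
Append $\ell-1$ transpositions that cut the $d$-cycle into cycles of lengths $\mu_i$, and then $2g$ copies of any transposition. Suppose $d=5$ and $b\ge5$. If $\ell\ge2$ there are five choices for the first cut, and if $\ell=1$ there are ten choices for the repeated transposition. Different choices give different points of $X$, because the tree has trivial centralizer.
\end{proof}

Two transpositions are \emph{equal}, \emph{disjoint}, or \emph{adjacent}, according as they share two, zero, or one vertex.

\begin{lemma}\label{lemma:orders}
Let $d\ge5$. The orbit of a point of $X$ under $\sigma_i$ has length $1$, $2$ or $3$, according as $t_i,t_{i+1}$ are equal, disjoint, or adjacent. For each $i$, orbits of lengths $2$ and $3$ both occur.
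\end{lemma}

\begin{proof}
These are the lengths of the orbits on tuples. It remains to show that if $t_i\ne t_{i+1}$, then no $c\in S_d$ conjugates the tuple to its image under $\sigma_i$.

Let $V$ be the set of three or four vertices of $t_i$ and $t_{i+1}$. Such a $c$ would preserve $V$. It would act on $V$ as a $3$-cycle in the adjacent case, and would exchange the two edges in the disjoint case. So it would fix no point of $V$. But $d>|V|$, so some other entry $t_j$ joins $V$ to its complement. As $c$ commutes with $t_j$ and preserves $V$, it fixes the endpoint of $t_j$ in $V$, a contradiction.

The last assertion holds for $\sigma_1$ by Lemma \ref{lemma:trees}, and for $\sigma_i$ by conjugation.
\end{proof}

\begin{lemma}\label{lemma:rigid}
Let $Y$ and $Y'$ be Hurwitz sets of the same length $b$, both of degree at least five. If there is a $B_b$-equivariant bijection $Y\to Y'$, then $Y=Y'$.
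\end{lemma}

\begin{proof}
Suppose that $(t_1,\dots,t_b)$ corresponds to $(t'_1,\dots,t'_b)$. The move $\sigma_k^{-1}$ shifts an entry one place to the left without changing it. So for $i<j$ there is a braid, independent of the tuple, that brings the $i^{th}$ and $j^{th}$ entries unchanged to the first two places.

By Lemma \ref{lemma:orders}, $t_i,t_j$ are equal, disjoint or adjacent exactly when $t_i',t_j'$ are. Thus $t_i\mapsto t_i'$ is an isomorphism between the line graphs of the two underlying simple graphs. Whitney's theorem \cite{whitney} states that, for connected graphs with at least five vertices, every such isomorphism is induced by a bijection of the vertices. Hence the two tuples have the same degree and are conjugate.
\end{proof}

\section{Winding numbers}\label{section:winding}

In this section we specialize to polynomials and prove the upper bound in Theorem \ref{thm:B}. Put $X=X(n,0,(n))$, and let $\widetilde X$ be the fiber of the Lyashko--Looijenga map.

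The surface of a point $x\in X$ has a single cylinder at infinity, of circumference $2\pi n$. It contains $n$ horizontal rays on which $f$ is real and positive. A lift of $x$ to $\widetilde X$ amounts to a choice of one of these rays, namely the one asymptotic to the positive real axis. Numbering the strips from the chosen ray identifies $\widetilde X$ with the set of tuples of $n-1$ transpositions whose product is a fixed $n$-cycle. The group $\Z/n\Z$ acts by rotating the ray, that is, by conjugation by this cycle. The action is free and commutes with $B_{n-1}$.

\begin{definition}[Winding number]
Choose a section $s:X\to\widetilde X$. For $\beta\in B_{n-1}$ and $x\in X$, define $w(\beta,x)\in\Z/n\Z$ by
\[
\beta\, s(x)=w(\beta,x)\cdot s(\beta x).
\]
The \emph{total winding number} of $\beta$ is $W(\beta)=\sum_{x\in X}w(\beta,x)$.
\end{definition}

The function $w$ is a crossed homomorphism, and it embeds the monodromy group $\widetilde G$ of $\widetilde X$ in $(\Z/n\Z)^X\rtimes G(X)$. Its sum $W$ is a homomorphism and does not depend on $s$. Write $V_0\le(\Z/n\Z)^X$ for the subgroup of vectors with sum zero.

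\begin{lemma}\label{lemma:upper}
Let $n\ge5$. Then $\widetilde G\le V_0\rtimes G(X)$. Moreover, $\sigma_1$ is an odd permutation of $X$ if and only if $n\equiv1\pmod4$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:orders}, each orbit of $\sigma_1$ in $\widetilde X$ maps bijectively to an orbit in $X$. We may therefore choose $s$ to be $\sigma_1$-equivariant, which shows that $W(\sigma_1)=0$. The generators are conjugate, so $W=0$.

In a uniformly random tree on $n$ labeled vertices, the Pr\"ufer code shows that each valence has the form $1+k$ with $k$ binomial of parameters $(n-2,1/n)$. The expected number of ordered pairs of adjacent edges is therefore
\[
n\,\mathbb E[k(k+1)]=\frac{3(n-1)(n-2)}{n}.
\]
So the first two edges are adjacent in a proportion $3/n$ of the points of $X$. Thus $\sigma_1$ has $n^{n-4}(n-3)/2$ cycles of length two, and its other cycles have length three. For $n\ge5$ this number is odd exactly when $n\equiv1\pmod4$.
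\end{proof}

\section{Constructing monodromy elements}\label{section:construct}

Here we produce elements of $G(X)$ that move few covers. We first recall how commutators shrink supports. We then apply this to shears to settle the case of quintics, and to cut surfaces to prepare the inductive step.

\subsection{Commutators}
Write $[a,a']=aa'a^{-1}a'^{-1}$. The following two facts are elementary and standard (cf.\ \cite{DM}).
\begin{enumerate}
\item[(C1)] If $S=\supp(a)\cap\supp(a')$, then $\supp[a,a']\subset S\cup aS\cup a'S$. If $S=\{x\}$, then $[a,a']$ is a $3$-cycle on $\{x,ax,a'x\}$.
\item[(C2)] Let $G\le\Sym(X)$, and join two points if they lie in the support of a $3$-cycle of $G$. Then $G$ permutes the resulting connected components, and contains $\Alt(\Omega)$ for each component $\Omega$. We call these the \emph{$3$-cycle classes}.
\end{enumerate}

\begin{lemma}\label{lemma:threefibers}
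Let a group $K$ act on a set $O$, permuting the fibers of a map $O\to Y$. Suppose that all fibers have $q$ points, that $|Y|>4q$, and that the induced group on $Y$ contains $\Alt(Y)$. Then for any three distinct fibers $F_1,F_2,F_3$, some element of $K$ maps $F_1\to F_2\to F_3\to F_1$ and fixes every other point of $O$.
\end{lemma}

We call such an element a \emph{rotation of three fibers}.

\begin{proof}
Choose an odd prime $p$ with $q<p\le2q+1$. Since $2p-1\le|Y|$, there are two $p$-cycles in $\Alt(Y)$ whose supports meet in one point. Lift them to $K$ and raise the lifts to the power $q!$. The resulting elements still induce $p$-cycles with the same supports, and they act trivially on the fibers over their fixed points. By (C1), their commutator is a rotation of three fibers. Now conjugate, using that $\Alt(Y)$ is $3$-transitive.
\end{proof}

\subsection{Quintic polynomials}

\begin{proposition}\label{prop:quintic}
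For $X=X(5,0,(5))$, the group $G(X)$ contains $\Alt(X)$.
\end{proposition}

\begin{proof}
The set $X$ consists of the $25$ trees with edges labeled $1,2,3,4$. Call an edge \emph{inner} if neither endpoint is a leaf, and write $[i,j,k,l]$ for the path with edges in that order.

Consider the iterated shear $A_4=\Delta_3^4$. If the edge $4$ is not inner, then $t_1t_2t_3$ is a $4$-cycle, and $A_4$ fixes the tree. If it is inner, then deleting it leaves components with two and three vertices, so the cylinders being sheared have circumferences $4\pi$ and $6\pi$. In this case $A_4$ cyclically permutes the three ways of attaching the edge $4$ to the larger component. Thus $A_4$ is a product of three $3$-cycles, supported on the nine trees in which $4$ is inner.

The element $A_1=(\sigma_2\sigma_3)^{12}$ has the same description with the edge $1$ in place of $4$. There is also a braid that moves the second entry to the last place, altering that entry but none of the others. Conjugating $A_4$ by it gives a product $A_2$ of three $3$-cycles, supported on the trees in which $2$ is inner.

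The supports of $A_4$ and $A_1$ meet in the two trees $P=[2,1,4,3]$ and $P'=[3,1,4,2]$. The cycles through these trees have the following supports:
\[
\begin{array}{c|cc}
 & \text{through }P & \text{through }P'\\ \hline
A_4 & \{P,\ [1,2,4,3],\ *\} & \{P',\ [1,3,4,2],\ *\}\\
A_1 & \{P,\ [2,1,3,4],\ *\} & \{P',\ [3,1,2,4],\ *\}
\end{array}
\]
Each $*$ is a different tree having only one inner edge, which is $4$ in the first row and $1$ in the second. Among these ten trees, the edge $2$ is inner only in $[1,2,4,3]$ and $[3,1,2,4]$.

Choose $a=A_4^{\pm1}$ with $aP=[1,2,4,3]$, and choose $a'=A_1^{\pm1}$ with $a'P'\ne[3,1,2,4]$. Applying (C1) to each column, we see that $[a,a']$ has support $\{P,aP,a'P,P',aP',a'P'\}$. This set meets $\supp(A_2)$ only in $[1,2,4,3]$. Hence $[[a,a'],A_2]$ is a $3$-cycle.

By transitivity, the $3$-cycle classes all have size $5$ or all have size $25$. Suppose that they have size $5$. An element of order three that moved a class would move at least $15$ points, so $A_1,A_2,A_4$ preserve every class. The class of $P$ then contains the five trees in the first column. It also contains the two other trees in the cycle of $A_2$ through $[1,2,4,3]$, and these are not in the first column. This is a contradiction, so there is only one class.
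\end{proof}

\subsection{Cutting off a cone point}
For the rest of this section, let $X=X(d,g,\mu)$ with $d\ge5$ and $b\ge5$. Cut the surface along the cylinders just to the left of $x_b$, keep the left side, and extend those cylinders to infinity. On tuples this is the map
\[
\pi:(t_1,\dots,t_b)\map(t_1,\dots,t_{b-1}),
\]
where both sides are taken up to conjugation in $S_d$. It is equivariant for $B'=\langle\sigma_1,\dots,\sigma_{b-2}\rangle\cong B_{b-1}$, and its fibers have at most $Q=\binom d2$ points.

The graph of a cut surface has one or two components. We call the cut surface \emph{large} if all of its edges lie in one component, and that component has at least five vertices. Discard the isolated vertex, if there is one. By Theorem \ref{theorem:transitive}, the large cut surfaces then form a disjoint union of distinct Hurwitz sets, each of length $b-1$ and of degree $d$ or $d-1$. We call these the \emph{large components}. The fibers of $\pi$ over a given large component all have the same size.

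Everything in this subsection applies equally, with the same proofs, to the map $\pi'$ that deletes $t_1$, and to the group $\langle\sigma_2,\dots,\sigma_{b-1}\rangle$.

\begin{lemma}\label{lemma:sizes}
Let $q$ be the largest size of a fiber of $\pi$ or $\pi'$ over a large component. Then every large component $Y$ satisfies $|Y|>Q$ and $|Y|>4q$.
\end{lemma}

\begin{proof}
If $b=5$, then $Y=X(5,0,(5))$ and $Q\le15$. Either $d=5$ and the deleted entry cuts a $5$-cycle into two cycles of prescribed lengths, or $d=6$ and it attaches a leaf to a tree with five vertices. In both cases $q=5$.

If $b\ge6$, we use Lemma \ref{lemma:trees}. For $d\le6$ it gives $|Y|\ge125>4Q$, and for $d\ge7$ it gives $|Y|\ge(d-1)^3>4Q$.
\end{proof}

\begin{proposition}\label{prop:isolate}
Assume Theorem \ref{thm:A} for Hurwitz sets of length $b-1$, and let $Y$ be a large component. For any three fibers of $\pi$ over $Y$, there is an element of $B'$ that permutes them cyclically, in either prescribed order, and fixes every other point of $X$.
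\end{proposition}

\begin{proof}
Call a subgroup of $B'$ \emph{full} if its image in $\Sym(Y)$ contains $\Alt(Y)$. By assumption $B'$ is full. A normal subgroup of a full subgroup is full as soon as it acts nontrivially on $Y$. If two full subgroups normalize each other, then their intersection contains their commutator, and so is full.

We will cover $X\setminus\pi^{-1}(Y)$ by finitely many sets, each fixed pointwise by a full normal subgroup of $B'$. The intersection $K$ of these subgroups is then full and is supported on $\pi^{-1}(Y)$. The proposition follows by applying Lemmas \ref{lemma:threefibers} and \ref{lemma:sizes} to $K$. There are three kinds of cut surface to consider.

\para{Two components, both containing cone points} The pure braid group $P\lhd B'$ is full, since $\sigma_1^2$ acts nontrivially on $Y$ by Lemma \ref{lemma:orders}. Let $P_i\lhd P$ be the kernel of forgetting the $i^{th}$ strand. It contains the square of a standard generator, so it is full as well. Hence $\bigcap_iP_i$ is full, and it is normal in $B'$.

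A Hurwitz move between entries from different components only exchanges their places. So a pure braid acts on the entries of one component through the braid obtained by forgetting the strands of the other. Consequently $\bigcap_iP_i$ fixes every tuple with a cut surface of this kind.

\para{All cone points on four strips} This occurs only for $d=5$. A product of three transpositions in $S_4$ has order $2$ or $4$. So the shear $\Delta_3^4$ fixes every tuple of this kind, and the same is true of its normal closure in $B'$.

By Lemma \ref{lemma:trees}, some point of $Y$ begins with $(1\,2),(2\,3),(4\,5)$. On this point $\Delta_3^4$ acts as $\sigma_1^2$ does, and so moves it. The normal closure is therefore full.

\para{Another large component} Let $Y'\ne Y$ be a large component, and let $N$ be the kernel of the action of $B'$ on $Y'$. Suppose that $N$ acts trivially on $Y$. Then $G(Y)$ is a quotient of $G(Y')$. Both are alternating or symmetric groups of degree at least $25$, so the quotient map is an isomorphism and is induced by a bijection $Y'\to Y$. This contradicts Lemma \ref{lemma:rigid}. Hence $N$ is full.

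Let $N_0\le N$ be the kernel of the action of $B'$ on $\pi^{-1}(Y')$. The group $N$ preserves each fiber over $Y'$, so $N/N_0$ embeds in a product of copies of $S_Q$. Since $|Y|>Q$, the simple group $\Alt(Y)$ is not a section of such a product. So $N_0$ acts nontrivially on $Y$, and is full.
\end{proof}

\section{Generating the alternating group}\label{section:generating}

We now know how to rotate three fibers of either of the cuts $\pi$ and $\pi'$. In this section we play the two cuts against each other to obtain a $3$-cycle, and deduce Theorem \ref{thm:A}. We then return to winding numbers to prove Theorem \ref{thm:B}.

\subsection{Cutting at both ends}

\begin{lemma}\label{lemma:transverse}
Let $d\ge5$ and $b\ge5$. There is a point $x\in X$ such that $\pi(x)$ and $\pi'(x)$ are both large, and such that the fibers of $\pi$ and $\pi'$ through $x$ meet only in $x$.
\end{lemma}

\begin{proof}
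Let $x=(t_1,\dots,t_b)$, and call $t_2,\dots,t_{b-1}$ its middle entries. A second point in both fibers has representatives $(t_1,\dots,t_{b-1},s)$ and $(s',t_2,\dots,t_b)$. These are conjugate by some $c\in S_d$ that centralizes the middle entries, and $c\ne1$ because the point is not $x$. We choose $x$ so that no such $c$ exists.

Suppose first that $b\ge d+1$. Take a tuple that begins with a spanning tree, and bring its last entry to the front by Hurwitz moves that leave the others unchanged. The middle entries now generate $S_d$. So both cuts are large, and the centralizer is trivial.

Suppose next that $b=d$, so that $g=0$ and $\mu=(k,d-k)$. Let $t_2,\dots,t_d$ be a spanning tree whose last edge ends at a leaf $z$, and let $\gamma$ be its product. Let $t_1$ exchange $z$ and $\gamma^k(z)$, so that $t_1\gamma$ has type $\mu$. Both cuts are connected. The middle entries generate $S_{d-1}$, which has trivial centralizer in $S_d$.

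Finally suppose that $b=d-1$, so that $d\ge6$. Let $x$ be the path with its edges in order. Both cuts are large, of degree $d-1$. The only nontrivial element $c$ of the centralizer exchanges the two leaves. For this $c$, the edges $t_1$ and $s=ct_bc$ end at the same leaf, and the other leaf is isolated in $(t_1,\dots,t_{b-1},s)$. That tuple is then not a point of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We induct on $b$, for all $d\ge5$ at once. Always $b\ge d-1\ge4$, and the only Hurwitz set with $b=4$ is the one in Proposition \ref{prop:quintic}. So let $b\ge5$.

Take $x$ as in Lemma \ref{lemma:transverse}. Let $F$ and $F'$ be the fibers of $\pi$ and $\pi'$ through $x$, and let $Y$ and $Y'$ be the large components below them. Recall from Lemma \ref{lemma:sizes} that $|Y|,|Y'|>4q$. The set $F'$ meets at most $q$ fibers of $\pi$, so there are two fibers $F_2,F_3$ of $\pi$ over $Y$ that miss $F'$. The set $F\cup F_2\cup F_3$ meets at most $3q$ fibers of $\pi'$, so there are two fibers $F_2',F_3'$ of $\pi'$ over $Y'$ that miss it.

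Proposition \ref{prop:isolate} gives rotations $h$ of $F,F_2,F_3$ and $h'$ of $F',F_2',F_3'$. Their supports meet in $F\cap F'=\{x\}$. By (C1), $[h,h']$ is a $3$-cycle on $\{x,hx,h'x\}$.

Let $\Omega$ be the $3$-cycle class of $x$. It meets $F$, and it meets $F_2$ at $hx$. Given any other fiber $F_4$ over $Y$, there is a rotation of three fibers that carries $F_2$ to $F_4$ and does not involve $F$. This rotation fixes $x$, so it preserves $\Omega$. Hence $\Omega$ meets every fiber of $\pi$ over $Y$.

Now let $i\le b-2$. By Lemma \ref{lemma:orders} applied to $Y$, the class $\Omega$ contains a point in which $t_i,t_{i+1}$ are disjoint, and another in which they are adjacent. The first is fixed by $\sigma_i^2$ and the second by $\sigma_i^3$. Both of these braids therefore preserve $\Omega$, and so does $\sigma_i$.

The same argument with $\pi'$ shows that $\sigma_2,\dots,\sigma_{b-1}$ preserve $\Omega$. Thus $\Omega$ is invariant under $B_b$, and $\Omega=X$ by Theorem \ref{theorem:transitive}. By (C2), $G(X)$ contains $\Alt(X)$.
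\end{proof}

\subsection{Realizing winding numbers}
We return to the notation of Section \ref{section:winding}. Let $M\le V_0$ be the kernel of $\widetilde G\to G(X)$.

\begin{lemma}\label{lemma:nonconstant}
Let $n\ge5$, and let $r$ be a prime dividing $n$. The image of $M$ in $(\Z/r\Z)^X$ contains a nonconstant vector.
\end{lemma}

\begin{proof}
Let $\overline X$ be the quotient of $\widetilde X$ by $r\Z/n\Z$, and let $\overline G$ be the group induced on it. Suppose that every element of $\overline G$ acting trivially on $X$ is a constant translation of the fibers of $\overline X\to X$. Since $|X|=n^{n-3}>4r$, Theorem \ref{thm:A} and Lemma \ref{lemma:threefibers} provide rotations of any three of these fibers. Let $H\lhd\overline G$ be generated by all such rotations.

Suppose that $\gamma\in\overline G$ fixes three points of $X$, and let $h$ rotate the fibers over them. Then $[\gamma,h]$ acts trivially on $X$ and is supported on three fibers. It is constant by assumption, so it is trivial. It follows that $\gamma$ translates the three fibers by the same amount. In particular, a product of at most three rotations acts trivially on every fiber that it preserves, since it acts trivially on at least $|X|-9\ge2$ fibers.

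Fix $\bar x\in\overline X$ over $x\in X$. For each $y\ne x$, choose a rotation $h_y$ with $h_yx=y$, and put $h_x=1$. Then $s(y)=h_y\bar x$ defines a section. For any rotation $k$, the product $h_{ky}^{-1}kh_y$ preserves the fiber over $x$, and so fixes $\bar x$. Thus $k\,s(y)=s(ky)$, and the orbits of $H$ are the $r$ translates of $s(X)$.

The braid group permutes these orbits. It commutes with $\Z/r\Z$, so it acts on them by translations. Both $\sigma_i^2$ and $\sigma_i^3$ have fixed points in $\overline X$, so $\sigma_i$ acts as the zero translation. Hence $s(X)$ is invariant, contradicting the transitivity on $\widetilde X$ given by Theorem \ref{theorem:transitive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Theorem \ref{thm:A} and Lemma \ref{lemma:upper} show that $G(X)=G_n$ and that $\widetilde G\le V_0\rtimes G_n$. It remains to prove that $M=V_0$.

For a prime $r$ dividing $n$, the image of $M$ in $(\Z/r\Z)^X$ is invariant under $\Alt(X)$, and it contains a nonconstant vector by Lemma \ref{lemma:nonconstant}. Subtracting from this vector its image under a suitable $3$-cycle gives a nonzero vector $u$ supported on at most three points. Choose $x$ with $u_x\ne0$, and choose $y,z$ outside the support of $u$. Subtracting from $u$ its image under $(x\ y\ z)$ gives $u_x(e_x-e_y)$.

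The images of this vector under $\Alt(X)$ span the vectors with sum zero. So $M+rV_0=V_0$ for every prime $r$ dividing $n$, and therefore $M=V_0$.
\end{proof}

\end{document}
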